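\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{thmE}{Theorem E}
\newtheorem*{thmF}{Theorem F}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{convention*}{Convention}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\str}{\operatorname{str}}

\title{\textbf{On the coarse geometry of Higman's group}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every coarse embedding of Higman's group into itself is at bounded distance from a cyclic permutation of the standard generators followed by a left translation. In particular, a finitely generated torsion-free group quasi-isometric to Higman's group is isomorphic to it. More generally, we determine the coarse self-embeddings of all generalised Higman groups on at least four generators and prove that these groups are quasi-isometrically rigid, answering a question of Horbez--Huang. We also classify them up to quasi-isometry, and show that their non-trivial endomorphisms are automorphisms. The main step is to prove that a coarsely embedded Baumslag--Solitar group $BS(m,n)$, $|m|\neq|n|$, stays close to a coset of a vertex group.
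\end{abstract}

\medskip

The group
$$\mathrm{Hig}_k=\langle a_i,\ i\in\bbZ/k\bbZ\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2\rangle,\qquad k\geq4,$$
is infinite and has no proper subgroup of finite index \cite{Hig}. Higman's original group is $\mathrm{Hig}_4$. Martin \cite{Mar} used an action on a CAT(0) square complex to prove that every non-trivial endomorphism of $\mathrm{Hig}_4$ is an automorphism, and that $Aut(\mathrm{Hig}_4)=\mathrm{Hig}_4\rtimes\bbZ/4\bbZ$. The key point there is that the complex can be recovered from the Baumslag--Solitar subgroups of the group.

Horbez--Huang \cite{HH} considered the \textit{generalised Higman groups}
$$H_\sigma=\langle a_i,\ i\in\bbZ/k\bbZ\mid a_ia_{i+1}^{m_i}a_i^{-1}=a_{i+1}^{n_i}\rangle,\qquad \sigma=(m_i,n_i)_{i\in\bbZ/k\bbZ},$$
where $k\geq4$ and $m_i,n_i$ are non-zero integers with $|m_i|\neq|n_i|$. After inverting some generators and relations we may assume, and always will, that $0<m_i<|n_i|$. Let $F_\sigma$ be the group of cyclic permutations of the generators that preserve $\sigma$. The group $\widehat H_\sigma=H_\sigma\rtimes F_\sigma$ acts isometrically on $H_\sigma$ by $(h,\tau)\cdot g=h\tau(g)$. Horbez--Huang proved that $\widehat H_\sigma$ is the full automorphism group of the associated polygonal complex, and that $H_\sigma$ is superrigid for measure equivalence when $k\geq5$. They asked whether $H_\sigma$ is quasi-isometrically rigid for $k\geq4$, and observed that it would suffice to show that quasi-isometries coarsely preserve the cosets of the subgroups $\langle a_i,a_{i+1}\rangle$ \cite[Section 1.1]{HH}.\\

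The purpose of this article is to show that the rigidity found by Martin is a property of the word metric alone. A map $f$ between metric spaces is a \textit{coarse embedding} if
$$\delta_-(d(x,y))\leq d(f(x),f(y))\leq\delta_+(d(x,y))$$
for some non-decreasing functions $\delta_\pm$ tending to infinity, which we call the \textit{control} of $f$. Quasi-isometries are coarse embeddings, and so are injective morphisms between finitely generated groups, however distorted.

\begin{thmA}
Let $H_\sigma$ be a generalised Higman group. Every coarse embedding $f:H_\sigma\to H_\sigma$ is at bounded distance from a unique element of $\widehat H_\sigma$, and the distance is bounded in terms of $\sigma$ and the control of $f$. In particular, $f$ is a quasi-isometry, and the quasi-isometry group of $H_\sigma$ is $\widehat H_\sigma$.
\end{thmA}

For injective morphisms of $\mathrm{Hig}_4$, this gives back the co-Hopf property and the description of the automorphisms in \cite[Theorems B and C]{Mar}. For quasi-isometries, it answers the question of Horbez--Huang in all cases:

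\begin{thmB}
Let $G$ be a finitely generated group quasi-isometric to $H_\sigma$. Then there is a morphism $G\to\widehat H_\sigma$ with finite kernel and finite index image. If $H_\sigma=\mathrm{Hig}_k$ and $G$ is torsion-free, then $G\cong\mathrm{Hig}_k$. Two generalised Higman groups $H_\sigma,H_{\sigma'}$ are quasi-isometric if and only if $\sigma'$ is a cyclic permutation of $\sigma$.
\end{thmB}

The vertex groups themselves are much more flexible. The quasi-isometry group of $BS(1,n)$ is uncountable \cite{FM}, and the groups $BS(m,n)$ with $1<m<n$ are all quasi-isometric to one another \cite{Why}.

Theorem A comes from a statement about two groups $H=H_\sigma$ and $H'=H_{\sigma'}$, on $k$ and $k'$ generators. When $k=k'$, we call a morphism $H\to H'$ \textit{standard} if it has the form $a_i\mapsto(a'_{i+r})^{p_i}$, with $r\in\bbZ/k\bbZ$ and $p_i\geq1$.

\begin{thmC}
Let $f:H\to H'$ be a coarse embedding. Then $k'$ divides $k$. Suppose that $k\leq k'$, or that $m_i'=1$ for every $i$. Then $k=k'$, and $f$ is at bounded distance from a unique map $g\mapsto h\rho(g)$ with $h\in H'$ and $\rho$ an injective standard morphism. The distance is bounded in terms of $\sigma,\sigma'$ and the control of $f$.
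\end{thmC}

We do not know whether coarse embeddings exist in the remaining case, where $k>k'$ and $H'$ has a non-solvable vertex group (see Remark \ref{rmk:remaining}). For polygons of solvable Baumslag--Solitar groups, which include all the groups of \cite{Mar}, the picture is complete:

\begin{corD}
Suppose that all the $m_i$ and $m_i'$ equal $1$. Then $H$ coarsely embeds in $H'$ if and only if $k=k'$ and there are $r\in\bbZ/k\bbZ$ and integers $p_i\geq1$ such that, for every $i$,
$$n_i=(n'_{i+r})^{p_i}\quad\text{and}\quad\gcd(p_{i+1},n'_{i+r})=1.$$
\end{corD}

For instance, the group on four generators with relations $a_ia_{i+1}a_i^{-1}=a_{i+1}^8$ is a subgroup of $\mathrm{Hig}_4$, whereas the one with relations $a_ia_{i+1}a_i^{-1}=a_{i+1}^4$ does not coarsely embed in it.\\

The main work lies in the following coarse form of Martin's lemma that Baumslag--Solitar subgroups fix a vertex.

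\begin{thmE}
Let $B=\langle a,b\mid ab^ma^{-1}=b^n\rangle$ with $0<m<|n|$, and let $f:B\to H_\sigma$ be a coarse embedding. There is a coset $g\langle a_i,a_{i+1}\rangle$ whose $R$-neighbourhood contains $f(B)$, and such that $f(\langle b\rangle)$ is at finite Hausdorff distance from $g\langle a_{i+1}\rangle$. The constant $R$ depends only on $m,n,\sigma$ and the control of $f$.
\end{thmE}

Here is the idea. The Cayley complex of $B$ is a union of planes, and $f$ sends each plane to an infinite $2$-cycle of the Cayley complex of $H_\sigma$. Such a cycle has \textit{corners}, where pieces lying in $k$ different cosets meet. A segment of length $L$ in a coset of $\langle b\rangle$ is enclosed by loops of length $O(\log L)$, so the isoperimetric inequality of the polygonal complex allows only $O(\log^2L)$ corners near its image. Corners are thus so sparse that a random enclosing loop passes near a bounded number of them, and it follows that each plane has boundedly many corners. Finally, the branching of $B$ lets us add a corner to any plane that has one. So there are no corners at all, and Theorem E follows.

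The chain maps we use are those of coarse algebraic topology \cite{KK}, and the study of supports of top-dimensional cycles is borrowed from work on quasiflats \cite{BKS}. Fillings were used to obstruct coarse embeddings in \cite{KP}, and it is shown in \cite{HS} that Baumslag--Solitar groups do not coarsely embed in hyperbolic groups. To pass from Theorem E to Theorem C, we use an idea of Horbez--Huang: each generator is the distorted generator of one vertex group and the stable letter of the next, so rigidity can be carried around the polygon. We do not use their combinatorial rigidity theorem, which only concerns automorphisms.

The same tools describe morphisms that are not assumed to be injective.

\begin{thmF}
If $k\leq k'$, every non-trivial morphism $H\to H'$ is conjugate to a standard one, and in particular $k=k'$. Every non-trivial endomorphism of a generalised Higman group $H_\sigma$ is an automorphism, and $Aut(H_\sigma)\cong\widehat H_\sigma$.
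\end{thmF}

The proof adapts that of Martin, who treated endomorphisms when $k=4$, $m_i=1$ and $n_i\geq2$. Morphisms between the groups $\mathrm{Hig}_k$ were studied by Escalier--Horbez \cite[Section 17.1]{EH}, and $Aut(H_\sigma)$ was computed for $k\geq5$ in \cite{HH}. As noted in \cite{SV}, the automorphisms of the other groups on four generators were not known.\\

Section \ref{sec:prelim} sets up the complexes and defines corners. Theorem E is proved in Section \ref{sec:BS}, and Theorems A, B and C in Section \ref{sec:coarse}. Section \ref{sec:morphisms} contains the proofs of Theorem F and Corollary D.

\section{Preliminaries}\label{sec:prelim}

Groups carry the word metrics of their standard generators, and $N_R$ denotes the closed $R$-neighbourhood.

\subsection{Baumslag--Solitar complexes}

Let $B=\langle a,b\mid ab^ma^{-1}=b^n\rangle$ with $0<m<|n|$, and set $\lambda=|n|/m>1$. We recall the usual description of its Cayley $2$-complex $Y$ (see \cite{FM,Why}). The cosets of $\langle b\rangle$ span the \textit{horizontal lines} of $Y$, and those of $\langle a\rangle$ the \textit{vertical lines}. The \textit{height} is the morphism $\hgt:B\to\bbZ$ sending $a$ to $1$ and $b$ to $0$. The group $B$ acts on $\bbR$ by $a(x)=nx/m$ and $b(x)=x+1$, and the \textit{abscissa} of $y\in B$ is $x(y)=y(0)$.

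The horizontal lines are the vertices of the Bass--Serre tree $T$. The projection $\pi:B\to T$ and the abscissa extend to a homeomorphism $Y\to T\times\bbR$, with the following properties.
\begin{itemize}
\item Each vertex of $T$ has $|n|\geq2$ ascending edges and $m\geq1$ descending edges.
\item Over an edge of $T$ lies a \textit{strip}: a bi-infinite row of rectangular $2$-cells, in which consecutive cells share a vertical edge. A vertical edge lies in exactly two $2$-cells, and a vertical line crosses a strip at most once.
\item Measured by the abscissa, a horizontal edge at height $j$ has width $\lambda^j$, and a $2$-cell containing it has width at most $|n|\lambda^j$.
\item The Hausdorff distance between two horizontal lines is bounded in terms of their distance in $T$.
\end{itemize}

\subsection{Generalised Higman groups as polygons of groups}

Let $H=H_\sigma$, $B_i=\langle a_i,a_{i+1}\rangle$ and $\lambda_i=|n_i|/m_i$. The group $H$ is the fundamental group of a non-positively curved $k$-gon of groups. We use the following standard consequences (see \cite[Chapter II.12]{BH}, \cite[Section 1.1]{Mar}, \cite[Section 2]{HH}).

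The subgroup $B_i$ is isomorphic to $BS(m_i,n_i)$. The group $H$ acts on a simply connected complex $X$ of $k$-gons, whose polygons, edges and vertices are the elements $g$, the cosets $g\langle a_i\rangle$ and the cosets $gB_i$ respectively. Incidence is given by inclusion. The stabiliser $G_c$ of a cell $c$ fixes it pointwise. Links of vertices are simple bipartite graphs. Cutting each polygon into $k$ squares around its centre gives a CAT(0) square complex $X^\square$. In particular, $H$ is torsion-free.

Let $K$ be the Cayley $2$-complex of $H$. A coset $g\langle a_i\rangle$ spans a line in $K$, and a coset $gB_i$ spans a copy of the Cayley complex of $B_i$. We therefore call the edges of $X$ \textit{lines} and its vertices \textit{sheets}, and view them also as subsets of $H$ and as subcomplexes of $K$. The index $i$ is their \textit{type}. Each $2$-cell of $K$ lies in exactly one sheet. The line $e=g\langle a_i\rangle$ lies in exactly two sheets: it is horizontal in its \textit{origin} $o(e)=gB_{i-1}$ and vertical in its \textit{terminus} $t(e)=gB_i$. This is Martin's orientation of $X^{(1)}$. The type increases by one along a directed edge, and the boundary of a polygon is a directed cycle.

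The next lemma extends \cite[Lemma 2.1 and Corollary 2.3]{Mar}.

\begin{lem}\label{lem:stab}
Let $e$ be a line.
\begin{enumerate}
\item If $e'\neq e$ is a line of the sheet $t(e)$, then $G_e\cap G_{e'}=\{1\}$.
\item Let $g\in G_e$ be non-trivial. Every line fixed by $g$ has origin $o(e)$, and every sheet fixed by $g$, other than $o(e)$, is the terminus of such a line.
\end{enumerate}
\end{lem}

\begin{proof}
In $B$, the subgroup $\langle a\rangle$ meets the conjugates of $\langle b\rangle$ trivially, by comparing heights. Suppose that $ya^iy^{-1}=a^j\neq1$. Then $y$ preserves the axis of $a$ in $T$, so $y=a^sb^t$. It also preserves the unique fixed point $0$ of $a^j$ in $\bbR$, so $t=0$. This proves (1).

The fixed point set of $g$ in $X$ is convex and misses the open polygons, so it is a connected subgraph. By (1), the terminus of each of its edges has valence one in it. This gives (2).
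\end{proof}

Lines with the same origin have commensurable stabilisers, so by (1) they have distinct termini. Hence $X^{(1)}$ has no multiple edges, and $G_{o(e)}\cap G_{t(e)}=G_e$.

\begin{lem}\label{lem:inter}
\begin{enumerate}
\item If $e'\neq e$ is a line of $t(e)$, then $N_R(e)\cap N_R(e')$ is bounded for every $R$.
\item Two lines are at finite Hausdorff distance if and only if they have the same origin.
\item If an unbounded subset of a line $e$ lies in a bounded neighbourhood of a sheet $u\neq o(e)$, then there is a line from $o(e)$ to $u$.
\item For every $R$ there is $R'$ such that, for every line $e$, every $g\in H$ and every $i$,
$$N_R(o(e))\cap N_R(t(e))\subset N_{R'}(e),\qquad N_R(g\langle a_i\rangle)\cap N_R(g\langle a_{i+1}\rangle)\subset N_{R'}(g).$$
\end{enumerate}
\end{lem}

\begin{proof}
For cosets $c,c'$, the set $N_R(c)\cap N_R(c')$ is a finite union of orbits of $G_c\cap G_{c'}$. Indeed, to a point $y$ of this set we can associate elements $z,z'$ of length at most $R$ with $yz\in c$ and $yz'\in c'$, and two points with the same pair $(z,z')$ lie in the same orbit. Now apply Lemma \ref{lem:stab}. In (4), there are only finitely many configurations up to translation.
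\end{proof}

\subsection{Directed cycles}

\begin{lem}\label{lem:cycle}
Every embedded directed cycle of $X$ contains $k-1$ consecutive edges of some polygon. Every directed closed path of length $k$ is the boundary of a unique polygon.
\end{lem}

\begin{proof}
Fill the cycle with a reduced disc diagram $D$, which is a topological disc. Let $d_v$ be the number of faces at a vertex $v$ of $D$. With all angles equal to $\pi/2$, the combinatorial Gau\ss--Bonnet theorem \cite[Theorem 4.6]{MW} reads
$$\sum_{v\text{ interior}}(4-d_v)+\sum_{v\in\partial D}(2-d_v)+\sum_{\text{faces}}(4-k)=4.$$
The terms of the first and third sums are non-positive. At a boundary vertex, one boundary edge is incoming and the other outgoing. They lie on different sides of the bipartite link, so $d_v$ is odd.

We may assume that $D$ has more than one face. Cut $\partial D$ into arcs at the vertices with $d_v\geq3$. Each arc lies on a single face. Arcs on the same face are disjoint, since polygons are embedded. The interior vertices and the terminal vertex of an arc of length $j$ contribute at most $j-2$ to the second sum. So a face carrying $t\geq1$ arcs, of total length $J\leq k-t$, contributes together with these arcs at most $4-k+J-2t\leq4-3t$. For some face this contribution is positive, which forces $t=1$ and $J=k-1$.

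A directed closed path of length $k$ is embedded, as its vertices have distinct types. It contains all but one edge of a polygon, and also the last one because there are no multiple edges. Two consecutive edges lie on at most one polygon.
\end{proof}

\subsection{Flux and corners}\label{sec:corners}

All chains have coefficients in $\bbZ/2\bbZ$. Chains of the locally finite complexes $K$ and $Y$ are allowed to be infinite. For a $2$-chain $w$ of $K$ and a sheet $v$, we write $w_v$ for the part of $w$ in $v$.

Let $\epsilon$ be an edge of $K$ on a line $e$. The \textit{flux} of $w$ through $\epsilon$ is the coefficient of $\epsilon$ in $\partial w_{t(e)}$. In other words, it is the sum of the coefficients of the two $2$-cells having $\epsilon$ as a vertical side. If $\epsilon$ does not occur in $\partial w$, the flux is also the coefficient of $\epsilon$ in $\partial w_{o(e)}$.

For $g\in H$, let $\kappa_{g,i}(w)$ be the sum of the fluxes through the two edges labelled $a_i$ at $g$. Suppose that $g$ is not a vertex of $\partial w$. The $1$-cycle $\partial w_{gB_i}$ has an even number of edges at $g$, so $\kappa_{g,i}(w)=\kappa_{g,i+1}(w)$. Thus $\kappa_{g,i}(w)$ does not depend on $i$.

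\begin{definition}
A vertex $g$ of $K$ that is not on $\partial w$ is a \textit{corner} of $w$ if $\kappa_{g,i}(w)=1$.
\end{definition}

\begin{lem}\label{lem:corners}
\begin{enumerate}
\item Every finite $1$-cycle of $K$ bounds a unique finite $2$-chain, its \textup{filling}.
\item Let $\alpha$ be a closed edge path of $K$ that is a concatenation of $M$ paths, each contained in a sheet. Then the filling of $\alpha$ has at most $16M^2$ corners outside $\alpha$.
\item If a $2$-cycle has a finite non-zero number of corners, then it has flux $1$ through all the edges of some half-line.
\end{enumerate}
\end{lem}

\begin{proof}
For a polygon $g$ and one of its vertices $v$, let $Q(g,v)$ be the square of $X^\square$ containing $v$ and the centre of $g$. We define a map $\Pi$ from finite chains of $K$ to finite chains of $X^\square$. A vertex $g$ goes to the centre of the polygon $g$. The edge from $g$ to $ga_i$ goes to the path of length two joining the corresponding centres through the midpoint of $g\langle a_i\rangle$. A $2$-cell of a sheet $v$ goes to $\sum Q(g,v)$, summed over the four endpoints $g$ of its vertical sides.

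In the boundary of this sum, the edges containing $v$ cancel in pairs, and what remains is the image of the four sides of the rectangle. So $\Pi$ is a chain map. The coefficient of $Q(g,gB_i)$ in $\Pi(w)$ is $\kappa_{g,i}(w)$. Note that $X$ and $X^\square$, being contractible and $2$-dimensional, have no non-zero finite $2$-cycle.

(1) Fillings exist because $K$ is simply connected. If $w$ is a finite $2$-cycle, then $\Pi(w)=0$. The flux of $w$ is then constant along each line, hence zero. So $w$ is constant along each strip, hence zero.

(2) Let $\beta$ be one of the $M$ paths, contained in a sheet $v$. The union of the squares $Q(g,v)$, $g\in\beta$, is a cone with apex $v$. It contains $\Pi(\beta)$, as well as a path of length $4$ through $v$ with the same endpoints. Therefore $\Pi(\alpha)$ is homologous to a closed path of length $4M$, using only squares of polygons $g\in\alpha$. A closed path of length $L$ in a CAT(0) square complex bounds a diagram with at most $L^2$ squares, since the dual curves of a minimal diagram are embedded arcs crossing each other at most once \cite{Sag}. If $w$ is the filling of $\alpha$, uniqueness of fillings in $X^\square$ shows that $\Pi(w)$ has at most $16M^2$ squares in polygons $g\notin\alpha$.

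(3) The corners form a non-zero finite $2$-chain of $X$, whose boundary is thus non-zero. So some line contains an odd number of corners. The flux along this line changes exactly at the corners.
\end{proof}

\section{Coarse embeddings of Baumslag--Solitar groups}\label{sec:BS}

In this section, we prove Theorem E.

\begin{convention*}
We fix $B$, $H$ and a control, and $f:B\to H$ denotes a coarse embedding with this control. A constant is \textit{uniform} if it depends only on $B$, $H$ and the control. The letter $C$ stands for uniform constants, which may change from line to line. A \textit{geodesic} of $T$ is always bi-infinite.
\end{convention*}

\subsection{Essential cells}

Choose a geodesic word for each element of $H$. We extend $f$ to a chain map $f_\#$ from $Y$ to $K$. An edge from $y$ to $y'$, oriented by its label, goes to the path from $f(y)$ reading the word chosen for $f(y)^{-1}f(y')$. A $2$-cell goes to the filling of the image of its boundary. Only finitely many loops are filled, up to translation. So there is a uniform $R_0$ such that the path or chain associated to a cell containing $y$ lies in $N_{R_0}(f(y))$. As $f$ is proper, $f_\#$ is defined on infinite chains. The construction is compatible with left translations in $B$ and in $H$.

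For a geodesic $\gamma$ of $T$, the \textit{plane} $P_\gamma=\gamma\times\bbR$ is a $2$-cycle of $Y$. To each cell $c$ of $K$ we associate a function $\omega_c$ on the set of geodesics, with values in $\bbZ/2\bbZ$:
\begin{itemize}
\item for a $2$-cell $s$, $\omega_s(\gamma)$ is the coefficient of $s$ in $f_\#P_\gamma$;
\item for an edge $\epsilon$, $\omega_\epsilon(\gamma)$ is the flux of $f_\#P_\gamma$ through $\epsilon$;
\item for a vertex $g$, $\omega_g(\gamma)=1$ exactly when $g$ is a corner of $f_\#P_\gamma$.
\end{itemize}

\begin{definition}
A cell $c$ of $K$ is \textit{essential} if $\omega_c\neq0$.
\end{definition}

An essential cell is contained in an essential $2$-cell, hence in $N_{R_0}(f(y))$ for some $y$. If $\epsilon,\epsilon'$ are consecutive edges of a line meeting at $g$, and $s,s'$ are consecutive $2$-cells of a strip meeting along $\epsilon$, then
\begin{equation}\label{eq:jump}
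\omega_\epsilon+\omega_{\epsilon'}=\omega_g,\qquad\omega_s+\omega_{s'}=\omega_\epsilon.
\end{equation}

A plane is a sum of strips, so $\omega_c(\gamma)$ is a sum of contributions from the edges of $\gamma$. We say that a subtree $S\subset T$ \textit{carries} $\omega_c$ if the edges outside $S$ contribute zero. If $c$ is within distance $R$ of $f(y)$, then $\omega_c$ is carried by a ball about $\pi(y)$ whose radius is uniformly bounded in terms of $R$.

Write $\xi\eta$ for the geodesic between two ends of $T$, and set $\omega_c(\xi\xi)=0$. For any three ends we have
\begin{equation}\label{eq:add}
\omega_c(\xi\eta)=\omega_c(\xi\zeta)+\omega_c(\zeta\eta).
\end{equation}
In particular, if $c$ is essential, every end $\zeta$ is an end of a geodesic on which $\omega_c=1$.

\begin{lem}\label{lem:dense}
There is a uniform $R_1$ such that $N_{R_1}(f(y))$ contains an essential $2$-cell for every $y\in B$.
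\end{lem}

\begin{proof}
Let $Z$ be the subcomplex of $K$ formed by the cells whose vertices are in $N_{R_0}(f(B))$. For each vertex $z$ of $Z$, choose $\bar f(z)\in B$ with $d(f\bar f(z),z)\leq R_0$. Adjacent vertices have uniformly close images. As above, $\bar f$ extends to a chain map $\bar f_\#$ from $Z$ to $Y$ that sends each cell uniformly close to the images of its vertices.

The map $\bar ff$ is uniformly close to the identity. For $y\in B$, let $\Theta(y)$ be a shortest path from $y$ to $\bar ff(y)$. For an edge $\epsilon$ of $Y$, let $\Theta(\epsilon)$ be the filling of the cycle $\epsilon+\bar f_\#f_\#\epsilon+\Theta(\partial\epsilon)$; it is uniformly close to $\epsilon$. For a $2$-cell $s$, the chain $s+\bar f_\#f_\#s+\Theta(\partial s)$ is a finite $2$-cycle of $Y$, so it vanishes. Summing over the cells of a plane $P$, we get $\bar f_\#f_\#P=P$.

Every $y$ lies on a $2$-cell of some plane $P$. This cell occurs in $\bar f_\#s'$ for some $2$-cell $s'$ of $f_\#P$. Then $s'$ is essential and uniformly close to $f(y)$.
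\end{proof}

We take $R_1$ larger than $R_0$ and than the diameters of the $2$-cells of $K$.

\begin{lem}\label{lem:same}
A set of essential cells with the same function $\omega$ lies in a bounded neighbourhood of $f(\langle b\rangle)$.
\end{lem}

\begin{proof}
Each of these cells $c$ is within $R_0$ of some $f(y_c)$, and $\omega_c$ is carried by a ball of uniform radius about $\pi(y_c)$. Suppose that two of these balls are separated by a vertex $t$ lying in neither. As $t$ has valence at least $3$, some branch at $t$ contains neither ball. Let $\zeta$ be an end of that branch. A geodesic ending at $\zeta$ enters at most one other branch at $t$, so it misses one of the two balls. Thus $\omega$ vanishes on all such geodesics, and $\omega=0$ by \eqref{eq:add}, a contradiction. Hence the vertices $\pi(y_c)$ form a bounded set, and the points $y_c$ lie in a bounded neighbourhood of $\langle b\rangle$.
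\end{proof}

\subsection{Embeddings without corners}

We will use the fact that a coarse embedding $\bbZ\to\bbZ$ is coarsely onto. Indeed, its steps are bounded, so the images of the two half-lines would come close to each other infinitely often if they went in the same direction. Consequently, a line of $K$ lying in a bounded neighbourhood of $f(\langle b\rangle)$ is at finite Hausdorff distance from it.

\begin{prop}\label{prop:nocorner}
Suppose that no vertex is essential. Then all the essential $2$-cells lie in a single sheet $v$, and $f(\langle b\rangle)$ is at finite Hausdorff distance from the horizontal lines of $v$.
\end{prop}

\begin{proof}
By \eqref{eq:jump}, all the edges of a line have the same function $\omega$. By Lemma \ref{lem:same}, a line containing an essential edge is thus at finite Hausdorff distance from $f(\langle b\rangle)$.

Suppose that $\epsilon$ is an essential edge, on a line $e$. Consider the strip of $t(e)$ containing $\epsilon$. Its other vertical edges lie on other lines of $t(e)$. These lines are not at finite Hausdorff distance from $e$ by Lemma \ref{lem:inter}(1), so these edges are not essential. By \eqref{eq:jump}, the function $\omega_s$ is the same for all $2$-cells $s$ of the strip on a given side of $\epsilon$, and it is non-zero for at least one side. By Lemma \ref{lem:same}, this half-strip lies in a bounded neighbourhood of $f(\langle b\rangle)$, hence of $e$. It contains half of a horizontal line of $t(e)$, which contradicts Lemma \ref{lem:inter}(1).

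So no edge is essential, and $\omega_s$ is constant along every strip. By Lemma \ref{lem:same} again, a sheet containing an essential $2$-cell has a horizontal line at finite Hausdorff distance from $f(\langle b\rangle)$. There is at most one such sheet by Lemma \ref{lem:inter}(2), and at least one by Lemma \ref{lem:dense}.
\end{proof}

It remains to show that there is never an essential vertex. For this we need a local form of the proposition.

\begin{definition}
A point $y\in B$ is \textit{regular} if the essential $2$-cells contained in $N_{2R_1}(f(y))$ all lie in one sheet, denoted $v(y)$. Otherwise $y$ is \textit{singular}.
\end{definition}

By Lemma \ref{lem:dense}, the sheet $v(y)$ is well defined and within $R_1$ of $f(y)$, and $v(y)=v(y')$ for adjacent regular points $y,y'$.

\begin{lem}\label{lem:local}
There is a uniform $R_2$ such that, for every singular point $y$, there is an essential vertex within $R_2$ of $f(y)$. Every essential edge is uniformly close to an essential vertex.
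\end{lem}

\begin{proof}
If the first assertion fails, there are maps $f_j$ with the given control, and singular points $y_j$, such that $f_j$ has no essential vertex within $j$ of $f_j(y_j)$. After translating, we may assume that $y_j=1$ and $f_j(1)=1$. A subsequence converges pointwise to a map $f$ with the same control. For a fixed cell $c$, the function $\omega_c$ depends only on the restriction of the map to a fixed ball of $B$, so it is the same for $f$ and for $f_j$ when $j$ is large. Thus $f$ has no essential vertex and $1$ is singular for $f$. This contradicts Proposition \ref{prop:nocorner}.

An essential edge on a line $e$ lies in an essential $2$-cell of $o(e)$ and in one of $t(e)$. The first of these is contained in some $N_{R_0}(f(y))$, and then $y$ is singular.
\end{proof}

\subsection{Counting corners}

\begin{lem}\label{lem:loop}
Let $D$ be a finite subcomplex of a plane $P$ that is homeomorphic to a disc, and suppose that $\partial D$ contains at most $M$ singular points. Then $f_\#P$ has at most $C(M+1)^2$ corners at distance more than $C$ from the images of the vertices of $P\setminus\mathring D$.
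\end{lem}

\begin{proof}
For a vertex $y$ of $\partial D$, let $f'(y)$ be a point of $v(y)$ within $R_1$ of $f(y)$ if $y$ is regular, and let $f'(y)=f(y)$ otherwise. For consecutive vertices $y,y'$, join $f'(y)$ to $f'(y')$ by a path of uniformly bounded length. When $y$ and $y'$ are both regular, choose this path inside the sheet $v(y)=v(y')$; this is possible because the subgroups $B_i$ are coarsely embedded in $H$.

Every edge of $K$ lies in a sheet, so the resulting loop $\alpha$ is a concatenation of at most $C(M+1)$ paths contained in sheets. The cycle $\alpha+f_\#\partial D$ is a sum of uniformly short loops near $f(\partial D)$. Hence the filling of $\alpha$ agrees with $f_\#D$, and so with $f_\#P$, outside a uniform neighbourhood of the images of the vertices of $P\setminus\mathring D$. The result follows from Lemma \ref{lem:corners}(2).
\end{proof}

We apply this lemma to the following discs. Call a geodesic $\gamma$ \textit{ascending} if it is the union of a finite segment and two ascending rays. Each vertex of $T$ has at least two ascending edges, so a geodesic can be made ascending by changing it outside any given finite subtree.

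Let $\gamma$ be ascending, and let $N$ exceed the heights on its finite segment. The vertices of $\gamma$ of height at most $N$ span a segment $\gamma_N$. For $\theta\in[\lambda^N,2\lambda^N]$, the \textit{box} $D(\gamma,N,\theta)$ is the union of the $2$-cells whose interior meets $\gamma_N\times(-\theta,\theta)$. It is a disc. Its boundary consists of two horizontal segments at height $N$, which have uniformly bounded length, and of two \textit{sides}. A vertex $y$ on a side satisfies
\begin{equation}\label{eq:side}
\big|\,|x(y)|-\theta\,\big|\leq|n|\lambda^{\hgt(y)}.
\end{equation}
In particular, the sides contain a uniformly bounded number of points on each horizontal line.

\begin{lem}\label{lem:sparse}
A horizontal segment of length $L$ contains at most $C\log^2(L+2)$ singular points.
\end{lem}

\begin{proof}
After translating, we may assume that the segment is $J=\{b^j:0\leq j\leq L\}$. Let $V$ be the set of essential vertices within $R_2$ of $f(J)$. By Lemma \ref{lem:local}, the number of singular points of $J$ is at most $C|V|$.

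The functions $\omega_g$, $g\in V$, are all carried by a ball $S$ of uniform radius about $\pi(1)$. Fix a finite set $\Gamma$ of ascending geodesics, depending only on $S$, such that every geodesic has the same edges in $S$ as some element of $\Gamma$. Each $g\in V$ is then a corner of $f_\#P_\gamma$ for some $\gamma\in\Gamma$.

Let $N=\lceil\log_\lambda(L+2)\rceil+N_0$ and $D=D(\gamma,N,\lambda^N)$ for $\gamma\in\Gamma$. A point within distance $R$ of $J$ has height at most $R$, and its abscissa is at most $L+R\lambda^R$ in absolute value. A vertex of $P_\gamma\setminus\mathring D$ has height at least $N$, or its abscissa is at least $\lambda^N$ in absolute value. So for a large enough uniform $N_0$, the set $V$ is as far from the images of these vertices as Lemma \ref{lem:loop} requires. The loop $\partial D$ has length at most $CN$, so $f_\#P_\gamma$ has at most $CN^2$ corners in $V$. Summing over $\Gamma$ gives $|V|\leq CN^2$.
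\end{proof}

Feeding this estimate back into Lemma \ref{lem:loop} gives a much stronger one.

\begin{prop}\label{prop:bounded}
The number of corners of $f_\#P_\gamma$ is uniformly bounded, independently of $\gamma$.
\end{prop}

\begin{proof}
Let $g_1,\ldots,g_q$ be distinct corners of $f_\#P_\gamma$. By changing $\gamma$ outside a finite subtree that carries all the $\omega_{g_i}$, we may assume that $\gamma$ is ascending. Let $N$ be large, and choose $\theta$ uniformly at random in $[\lambda^N,2\lambda^N]$.

Consider a vertex $t$ of $\gamma_N$, of height $N-j$. The points of the horizontal line $t$ that satisfy \eqref{eq:side} for some value of $\theta$ lie in a segment of length at most $4\lambda^j+2|n|$. By Lemma \ref{lem:sparse}, at most $C(j+1)^2$ of them are singular. Each one satisfies \eqref{eq:side} with probability at most $2|n|\lambda^{-j}$. The expected number of singular points on the sides of $D(\gamma,N,\theta)$ is therefore at most
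$$C\sum_{t\in\gamma_N}(N-\hgt(t)+1)^2\,\lambda^{-(N-\hgt(t))}.$$
The two ascending rays of $\gamma$ contribute at most $2\sum_{j\geq0}(j+1)^2\lambda^{-j}<\infty$ to this sum. The finitely many other vertices contribute an amount that tends to $0$ as $N\to\infty$.

Hence, for every large $N$, there is a $\theta$ for which the boundary of $D=D(\gamma,N,\theta)$ contains at most $C$ singular points, where $C$ does not depend on $\gamma$ or $q$. As $N\to\infty$, the set $P_\gamma\setminus\mathring D$ leaves every bounded subset of $Y$, so its image is eventually far from $g_1,\ldots,g_q$. Lemma \ref{lem:loop} now bounds $q$ uniformly.
\end{proof}

\subsection{There are no corners}

\begin{prop}\label{prop:none}
No vertex of $K$ is essential.
\end{prop}

\begin{proof}
Suppose otherwise. By Proposition \ref{prop:bounded}, we can choose $\gamma$ so that the number $q\geq1$ of corners of $f_\#P_\gamma$ is maximal. Let $S$ be a finite subtree that meets $\gamma$ and carries the functions of these $q$ corners.

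By Lemma \ref{lem:corners}(3), the cycle $f_\#P_\gamma$ has flux $1$ through infinitely many edges. Each of them is within $R_0$ of the image of a vertex of $P_\gamma$, and is uniformly close to an essential vertex by Lemma \ref{lem:local}. We obtain infinitely many distinct essential vertices $g_j$ such that $\omega_{g_j}$ is carried by a ball $S_j$ of uniform radius centred on $\gamma$.

A finite subtree carries the functions of only finitely many essential vertices. Indeed, finitely many geodesics realise all possible intersections with this subtree, and each of them gives finitely many corners. So the balls $S_j$ leave every bounded set. We can thus choose $j$ such that $g_j$ is not a corner of $f_\#P_\gamma$, and such that some edge $\delta$ of $\gamma$ separates $S$ from $S_j$. Let $\zeta$ be the end of $\gamma$ on the same side of $\delta$ as $S$.

By \eqref{eq:add}, there is a geodesic $\gamma'$ ending at $\zeta$ with $\omega_{g_j}(\gamma')=1$. It meets $S_j$, so it crosses $\delta$. It therefore coincides with $\gamma$ on the side of $\delta$ containing $S$. Then $f_\#P_{\gamma'}$ has the $q$ corners of $f_\#P_\gamma$ as well as $g_j$, contradicting maximality.
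\end{proof}

\begin{proof}[Proof of Theorem E]
By Proposition \ref{prop:none}, Proposition \ref{prop:nocorner} applies and provides a sheet $v$. By Lemma \ref{lem:dense}, we have $f(B)\subset N_{R_1}(v)$.
\end{proof}

\section{Geometry of the coarse embeddings}\label{sec:coarse}

In this section, we prove Theorems A, B and C. Let $f:H\to H'$ be a coarse embedding between generalised Higman groups. Objects attached to $H'$ carry a prime. A constant is now \textit{uniform} if it depends only on $H$, $H'$ and the control of $f$.

\subsection{The induced map}

\begin{prop}\label{prop:induced}
There are an injective morphism of directed graphs $f_*:X^{(1)}\to X'^{(1)}$ and a uniform $R$ such that $f(v)\subset N_R(f_*v)$ for every sheet $v$, and $f(e)$ is at Hausdorff distance at most $R$ from $f_*e$ for every line $e$.
\end{prop}

\begin{proof}
The restrictions of $f$ to the sheets are coarse embeddings of the groups $B_i$ with a common control. Theorem E gives, for each sheet $v$, a sheet $f_*v$ with $f(v)$ in a uniform neighbourhood of $f_*v$. It also shows that the images of the horizontal lines of $v$ are at finite Hausdorff distance from the horizontal lines of $f_*v$. By Lemma \ref{lem:inter}(2), this last property characterises $f_*v$.

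If $f_*u=f_*v$, then the horizontal lines of $u$ and $v$ have images at finite Hausdorff distance. So they are themselves at finite Hausdorff distance, and $u=v$.

Let $e$ be a line from $v$ to $u$. The set $f(e)$ is at finite Hausdorff distance from a horizontal line of $f_*v$, and lies in a neighbourhood of $f_*u\neq f_*v$. By Lemma \ref{lem:inter}(3), there is a line from $f_*v$ to $f_*u$, which we call $f_*e$. By Lemma \ref{lem:inter}(4), $f(e)$ lies in a uniform neighbourhood of $f_*e$. Composing $f$ with a nearest point projection gives a map $f_e:e\to f_*e$. This is a coarse embedding $\bbZ\to\bbZ$ with uniform control, so it is coarsely onto with a uniform constant.
\end{proof}

The boundary of a polygon of $X$ maps to a directed cycle of length $k$ in $X'$, so $k'$ divides $k$. Since $X$ is connected, there is an $r$ such that $f_*$ sends cells of type $i$ to cells of type $i+r$ modulo $k'$. We set
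$$p_i=\frac{\log\lambda_i}{\log\lambda'_{i+r}}>0.$$

\subsection{Heights}

A choice of base point equips each sheet with a height and an abscissa. Differences of heights do not depend on this choice.

\begin{lem}\label{lem:height}
If $e_1,e_2$ are horizontal lines of a sheet of type $i$, then
$$\hgt(f_*e_1)-\hgt(f_*e_2)=p_i\big(\hgt(e_1)-\hgt(e_2)\big).$$
In particular, $p_i$ is an integer.
\end{lem}

\begin{proof}
For a line $e$, view $f_e$ as a map $\bbZ\to\bbZ$ and define its \textit{stretch} by
$$\str(e)=\limsup_{|j|\to\infty}\frac{|f_e(j)|}{|j|}.$$
The map $f_e$ has uniformly bounded steps and fibres, so $1/C\leq\str(e)\leq C$ for a uniform $C$.

Let $v$ be a sheet of type $i$, and write $\lambda=\lambda_i$ and $\lambda'=\lambda'_{i+r}$. For a horizontal line $e$ of $v$, we have
\begin{equation}\label{eq:stretch}
\limsup_{y\in e,\ y\to\infty}\frac{|x(f_e(y))|}{|x(y)|}=\str(e)\,\lambda'^{\,\hgt(f_*e)}\,\lambda^{-\hgt(e)}.
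\end{equation}
The left-hand side does not depend on $e$. Indeed, given two horizontal lines $e_1,e_2$, every $y_1\in e_1$ is at bounded distance from some $y_2\in e_2$, and conversely. The points $f_{e_1}(y_1)$ and $f_{e_2}(y_2)$ are then at bounded distance in $H'$, hence in the sheet $f_*v$. As the heights are fixed, both $x(y_1)-x(y_2)$ and $x(f_{e_1}(y_1))-x(f_{e_2}(y_2))$ are bounded.

Taking logarithms in \eqref{eq:stretch}, we see that $\hgt(f_*e)-p_i\hgt(e)$ is bounded as $e$ ranges over the horizontal lines of $v$. Now let $\ell$ be a vertical line of $v$, let $y_j$ be its point of height $j$, and let $e_j$ be the horizontal line through $y_j$. The point $f_\ell(y_j)$ is uniformly close to $f_*e_j$, so its height is $p_ij+O(1)$. Since the height parametrises $f_*\ell$, we get $\str(\ell)=p_i$.

Every line is vertical in its terminus, so every line of type $i$ has stretch $p_i$, for every $i$. In particular, all the horizontal lines of $v$ have the same stretch $p_{i+1}$. Returning to \eqref{eq:stretch}, we find that $\hgt(f_*e)-p_i\hgt(e)$ is constant.
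\end{proof}

\subsection{Polygons}

\begin{lem}\label{lem:full}
Suppose that $m_i'=1$ for every $i$. If there is a line from $f_*v$ to $f_*u$, then there is a line from $v$ to $u$.
\end{lem}

\begin{proof}
Let $\ell$ be the line from $f_*v$ to $f_*u$, and let $T'$ be the Bass--Serre tree of the sheet $f_*u$. Each vertex of $T'$ has a single descending edge. So any two descending rays eventually coincide, and a ray along which the height tends to $-\infty$ is descending.

Let $e_0,e_1,\ldots$ be a descending ray of horizontal lines of $u$. Consecutive vertices $f_*e_j$ of $T'$ are at bounded distance, and their heights decrease linearly by Lemma \ref{lem:height}. They form a quasi-geodesic ray, which is at finite Hausdorff distance from a descending ray. The vertical line $\ell$ also projects onto a geodesic containing a descending ray. Hence half of $\ell$ lies in a bounded neighbourhood of $\bigcup_jf_*e_j$, and so of $f(u)$.

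On the other hand, $\ell$ is horizontal in $f_*v$, so it is at finite Hausdorff distance from $f(e)$ for any horizontal line $e$ of $v$. Thus an unbounded subset of $e$ lies in a bounded neighbourhood of $u$, and we conclude by Lemma \ref{lem:inter}(3).
\end{proof}

\begin{proof}[Proof of Theorem C]
We have seen that $k'$ divides $k$, so $k=k'$ if $k\leq k'$. Suppose instead that all the $m_i'$ equal $1$, and let $g$ be a polygon of $X$. By Lemma \ref{lem:cycle}, the embedded directed cycle $f_*(\partial g)$ contains $k'-1$ consecutive edges of a polygon of $X'$. The last edge of that polygon goes from $f_*v$ to $f_*u$, where $v$ comes $k'-1$ steps after $u$ on $\partial g$. By Lemma \ref{lem:full}, there is a line from $v$ to $u$. Comparing types shows that $k$ divides $k'$, so again $k=k'$.

By Lemma \ref{lem:cycle}, the cycle $f_*(\partial g)$ now bounds a unique polygon $\psi(g)\in H'$. The map $\psi:H\to H'$ is injective because $f_*$ is, and
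$$f_*(g\langle a_i\rangle)=\psi(g)\langle a'_{i+r}\rangle\quad\text{for all }g\text{ and }i.$$
The point $f(g)$ is uniformly close to each of these lines, so it is uniformly close to $\psi(g)$ by Lemma \ref{lem:inter}(4).

The points $\psi(g)$ and $\psi(ga_i)$ lie on the same vertical line $f_*(g\langle a_i\rangle)$ of the sheet $f_*(gB_i)$. They lie on the horizontal lines $f_*(g\langle a_{i+1}\rangle)$ and $f_*(ga_i\langle a_{i+1}\rangle)$ respectively, whose heights differ by $p_i$ by Lemma \ref{lem:height}. Therefore
$$\psi(ga_i)=\psi(g)\,(a'_{i+r})^{p_i}\quad\text{for all }g\text{ and }i.$$
It follows that $\rho(g)=\psi(1)^{-1}\psi(g)$ is an injective standard morphism, which proves existence.

For uniqueness, suppose that $f$ is at bounded distance from $g\mapsto h_1\rho_1(g)$, where $\rho_1$ is standard with shift $r_1$. This map sends the horizontal lines of $gB_i$ into horizontal lines of $h_1\rho_1(g)B'_{i+r_1}$, so the latter sheet is $f_*(gB_i)$. Hence the polygon $h_1\rho_1(g)$ has the same vertices as $\psi(g)$, and is equal to it.
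\end{proof}

\begin{rmk}\label{rmk:remaining}
If $f$ is an injective morphism, the conclusion of Lemma \ref{lem:full} holds without any assumption on $H'$. Indeed, $f_*$ is then equivariant. If $e$ is horizontal in $v$, the image of some non-trivial $g\in G_e$ fixes the line from $f_*v$ to $f_*u$. So $g$ fixes $u$, and Lemma \ref{lem:stab}(2) applies. Thus there is never an injective morphism $H\to H'$ when $k\neq k'$. In the case left open by Theorem C, a coarse embedding could therefore not be close to a translate of a morphism.
\end{rmk}

\subsection{Quasi-isometric rigidity}

\begin{lem}\label{lem:standard}
Suppose that there are standard morphisms $\rho:H\to H'$ and $H'\to H$. Then $\rho(a_i)=a'_{i+r}$ and $(m_i,n_i)=(m'_{i+r},n'_{i+r})$ for some $r$ and every $i$. In particular, the standard endomorphisms of $H_\sigma$ are the elements of $F_\sigma$.
\end{lem}

\begin{proof}
Write $\rho(a_i)=(a'_{i+r})^{p_i}$. Evaluating the $i$-th relation in the affine action of $B'_{i+r}$ gives $\lambda_i=(\lambda'_{i+r})^{p_i}$. So $\prod_i\log\lambda_i\geq\prod_i\log\lambda_i'$, with equality only if all the $p_i$ equal $1$. The morphism $H'\to H$ gives the reverse inequality, so all exponents of both morphisms equal $1$. By Britton's Lemma, $(m_i,n_i)$ is then a positive integer multiple of $(m'_{i+r},n'_{i+r})$. Comparing $\prod_im_i$ with $\prod_im_i'$ in the same way shows that these pairs are equal.
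\end{proof}

\begin{proof}[Proof of Theorem A]
Combine Theorem C for $H=H'$ with Lemma \ref{lem:standard}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $q:G\to H_\sigma$ be a quasi-isometry with quasi-inverse $\bar q$. The maps $y\mapsto q(g\,\bar q(y))$, $g\in G$, are quasi-isometries of $H_\sigma$ with common constants. By Theorem A, they are within a common distance of unique elements $\Phi(g)\in\widehat H_\sigma$. Uniqueness implies that $\Phi$ is a morphism.

The point $\Phi(g)\cdot1$ is at bounded distance from $q(g\,\bar q(1))$, independently of $g$. So $\Phi$ has finite kernel, and $\Phi(G)$ has finitely many orbits in $H_\sigma=\widehat H_\sigma/F_\sigma$. Hence $\Phi(G)$ has finite index.

If $H_\sigma=\mathrm{Hig}_k$, which has no proper subgroup of finite index, then $\Phi(G)=\mathrm{Hig}_k\rtimes F$ for some subgroup $F$ of $F_\sigma$. If $G$ is torsion-free, then $\ker\Phi$ is trivial, and so is $F$.

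Finally, if $H_\sigma$ and $H_{\sigma'}$ are quasi-isometric, then $k$ and $k'$ divide each other. Theorem C provides standard morphisms in both directions, and Lemma \ref{lem:standard} applies. The converse is clear.
\end{proof}

\section{Geometry of the morphisms}\label{sec:morphisms}

In this section, we prove Theorem F and Corollary D.

\begin{proof}[Proof of Theorem F]
Let $\rho:H\to H'$ be non-trivial, and set $c_i=\rho(a_i)$. If $c_i=1$, then $c_{i+1}^{n_i-m_i}=1$, so $c_{i+1}=1$ because $H'$ is torsion-free. Hence all the $c_i$ have infinite order. Fix $i$, and write $(m,n)=(m_{i-1},n_{i-1})$, so that $c_{i-1}c_i^mc_{i-1}^{-1}=c_i^n$.

We claim that some non-trivial power of $c_i$ fixes a line. The relation shows that $c_i$ has translation length zero on $X'^{\square}$. Cellular isometries of this complex are semisimple \cite{Bri}, so $c_i$ fixes a sheet $v$. If the claim fails, then $v$ is the only fixed point of each non-trivial power of $c_i$, and so $c_{i-1}$ fixes $v$ as well. The relation then shows that $c_i$ has translation length zero on the Bass--Serre tree of $G_v$. So $c_i$ fixes a horizontal line of $v$, a contradiction.

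By Lemma \ref{lem:stab}(2), the lines fixed by non-trivial powers of $c_i$ have a common origin $v_{i-1}$. Both $c_{i-1}$ and $c_i$ permute these lines, so they fix $v_{i-1}$. In the affine action of $G_{v_{i-1}}$, a power of $c_i$ is a non-trivial translation. Hence $c_i$ has height zero in this group. Since $|n|>m$, the relation forces $c_{i-1}$ to have positive height in it.

Thus $c_i$ has height zero in $G_{v_{i-1}}$ and positive height in $G_{v_i}$, so $v_{i-1}\neq v_i$. By Lemma \ref{lem:stab}(2), there is a line $e_i$ from $v_{i-1}$ to $v_i$. It is fixed by $c_i$, since its endpoints are. The lines $e_i$ form a directed closed path of length $k$, so $k'$ divides $k$. If $k\leq k'$, then $k=k'$, and this path bounds a polygon by Lemma \ref{lem:cycle}. After conjugating $\rho$, we may assume that this polygon is $1$. Then $c_i=(a'_{i+r})^{p_i}$ for some $r$, where $p_i>0$ is the height of $c_i$ in $G_{v_i}$.

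When $H=H'$, Lemma \ref{lem:standard} shows that $\rho$ has the form $g\mapsto h\tau(g)h^{-1}$ with $(h,\tau)\in\widehat H_\sigma$. This automorphism is at bounded distance from $g\mapsto h\tau(g)$, so it determines $(h,\tau)$ by Theorem A.
\end{proof}

\begin{proof}[Proof of Corollary D]
By Theorem C, $H$ coarsely embeds in $H'$ if and only if $k=k'$ and there is an injective standard morphism. Reindex so that $r=0$. The assignment $a_i\mapsto(a_i')^{p_i}$ defines a morphism $\rho$ if and only if $n_i=(n_i')^{p_i}$ for every $i$. Suppose that this holds.

The groups $B_i$ and $B_i'$ act faithfully on $\bbR$. The morphism $\rho$ maps $B_i$ isomorphically onto the group of affine maps
$$x\mapsto(n_i')^{p_ij}x+z,\qquad j\in\bbZ,\quad z\in p_{i+1}\bbZ[1/n_i'].$$
So an element of $B_i$ whose image is in $\langle a_i'\rangle$ belongs to $\langle a_i\rangle$. The same statement holds for $a_{i+1}$ if and only if $p_{i+1}\bbZ[1/n_i']\cap\bbZ=p_{i+1}\bbZ$, that is, if and only if $\gcd(p_{i+1},n_i')=1$. If $\rho$ is injective, it sends distinct lines into distinct lines by Proposition \ref{prop:induced}. The coprimality condition is therefore necessary.

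Conversely, assume this condition, and consider the $\rho$-equivariant map $X^\square\to X'^{\square}$. It is injective on links by the previous paragraph. The image of a link is a full subgraph. This is clear at centres of polygons and at midpoints of edges. At a sheet, it follows from the equality
$$\rho(B_i)\cap\langle a_{i+1}'\rangle\langle a_i'\rangle=\rho\big(\langle a_{i+1}\rangle\langle a_i\rangle\big),$$
which can be read from the description of $\rho(B_i)$ above. A combinatorial map between CAT(0) square complexes that embeds each link as a full subgraph is an isometric embedding \cite[Lemma 2.11]{HW}. Since $H$ acts freely on polygons, $\rho$ is injective.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKS} M. Bestvina, B. Kleiner and M. Sageev, Quasiflats in CAT(0) 2-complexes, \textit{Algebr. Geom. Topol.} 16 (2016).

\bibitem{Bri} M. R. Bridson, On the semisimplicity of polyhedral isometries, \textit{Proc. Amer. Math. Soc.} 127 (1999).

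\bibitem{BH} M. R. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{EH} A. Escalier and C. Horbez, Graph products and measure equivalence: classification, rigidity, and quantitative aspects, arXiv:2401.04635.

\bibitem{FM} B. Farb and L. Mosher, A rigidity theorem for the solvable Baumslag--Solitar groups, with an appendix by D. Cooper, \textit{Invent. Math.} 131 (1998).

\bibitem{HW} F. Haglund and D. T. Wise, Special cube complexes, \textit{Geom. Funct. Anal.} 17 (2008).

\bibitem{Hig} G. Higman, A finitely generated infinite simple group, \textit{J. London Math. Soc.} 26 (1951).

\bibitem{HH} C. Horbez and J. Huang, Measure equivalence rigidity among the Higman groups, arXiv:2206.00884.

\bibitem{HS} D. Hume and A. Sisto, Groups with no coarse embeddings into hyperbolic groups, arXiv:1702.03789.

\bibitem{KK} M. Kapovich and B. Kleiner, Coarse Alexander duality and duality groups, \textit{J. Differential Geom.} 69 (2005).

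\bibitem{KP} R. Kropholler and M. Pengitore, A coarse embedding theorem for homological filling functions, arXiv:2008.11090.

\bibitem{Mar} A. Martin, On the cubical geometry of Higman's group, \textit{Duke Math. J.} 166 (2017); arXiv:1506.02837.

\bibitem{MW} J. P. McCammond and D. T. Wise, Fans and ladders in small cancellation theory, \textit{Proc. London Math. Soc.} 84 (2002).

\bibitem{Sag} M. Sageev, Ends of group pairs and non-positively curved cube complexes, \textit{Proc. London Math. Soc.} 71 (1995).

\bibitem{SV} I. Soroko and N. Vaskou, Acylindrical hyperbolicity of automorphism groups and property $R_\infty$ for generalized Higman groups, arXiv:2604.27526.

\bibitem{Why} K. Whyte, The large scale geometry of the higher Baumslag--Solitar groups, \textit{Geom. Funct. Anal.} 11 (2001).

\end{thebibliography}

\end{document}
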